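\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\ff}{\mathbb F}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[On the non-recurrence of Hamiltonian flows]
{On the non-recurrence of Hamiltonian flows in Hofer's metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed symplectically aspherical manifold of dimension $2n$,
and $\varphi$ a Hamiltonian diffeomorphism of $M$. We treat the Floer
complex of a prime iterate $\varphi^p$ as a complex over the group ring of
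$\zz/p\zz$, and deduce that the spectral norms with coefficients in $\ff_p$
satisfy $\gamma(\varphi)\leq(4n+1)\gamma(\varphi^p)$.

It follows that the flow of a non-constant autonomous Hamiltonian on $M$
stays at a positive Hofer distance from the identity for all times $t\geq1$.
This settles the autonomous case of Polterovich's non-recurrence question in
all dimensions. For an arbitrary $\varphi\neq\mathrm{id}$ we obtain the same
conclusion for the prime iterates.
\end{abstract}
\maketitle

\section{Introduction}
\label{s:intro}

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, $n\geq1$.
Throughout the paper $M$ is \emph{symplectically aspherical}: the classes
$[\omega]$ and $c_1(M)$ vanish on $\pi_2(M)$. A smooth function
$H:\rr/\zz\times M\to\rr$ generates an isotopy $\varphi_H^t$, whose velocity
$X_t$ satisfies $\omega(X_t,\cdot)=dH_t$. Write $\varphi_H=\varphi_H^1$ and
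$\osc H_t=\max H_t-\min H_t$. The \emph{Hofer norm} of a Hamiltonian
diffeomorphism is
$$
\|\varphi\|=\inf\Big\{\int_0^1\osc H_t\,dt\ \Big|\ \varphi_H=\varphi\Big\}.
$$
It dominates the spectral norm $\gamma_\ff(\varphi)$, which is defined by
Floer theory for each field $\ff$.

By a theorem of L.~Polterovich \cite{Po}, the Hamiltonian group of $M$ has no
torsion. A question of his from 2002 (see \cite{AS}) asks for a metric version
of this fact: is it true that
\begin{equation}\label{f:conj}
\inf_{k\geq1}\|\varphi^k\|>0\qquad\text{for every }\varphi\neq\mathrm{id}\ ?
\end{equation}
The same statement for the spectral norm is known as the $\gamma$-rigidity
conjecture, see \cite{GG,AS}. Some hypothesis on $M$ is needed, as the
rotations of $S^2$ show. The autonomous form of the question is whether
\begin{equation}\label{f:aut}
\inf_{t\geq1}\|\varphi_H^t\|>0\qquad
\text{for every non-constant }H:M\to\rr .
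\end{equation}
One cannot expect to prove this by showing that the norm grows. If $H$ is
supported in a small ball, then $\gamma_\ff(\varphi_H^t)$ is bounded in $t$.

E.~\c{C}ineli, V.~Ginzburg and B.~G\"urel \cite{CGG2} proved that the
spectral norms of the iterates of a $C^\infty$-generic $\varphi$ are bounded
away from zero. E.~Shelukhin and J.~Zhao \cite{SZ} related the distance from
$\varphi^{p^k}$ to the identity to the growth of the number of periodic
points, and Shelukhin \cite{Sh2} excluded actions of the $p$-adic integers by
Hamiltonian homeomorphisms. The strongest results on the question itself that
we know of are in a recent preprint of H.~Alizadeh and E.~Shelukhin \cite{AS}.
They prove \eqref{f:conj} for surfaces of positive genus. In higher dimensions
they prove non-recurrence of autonomous flows when $M$ is symplectically
hyperbolic. That class does not contain the tori $T^{2n}$, nor any manifold
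with amenable fundamental group.

In this paper we prove \eqref{f:aut} for every symplectically aspherical
manifold, with an explicit bound. Let $\tau(H)\in(0,\infty]$ be the infimum of
the periods of the non-constant contractible periodic orbits of $H$. We show
that
\begin{equation}\label{f:main}
\|\varphi_H^t\|\ \geq\ \sup_p\gamma_{\ff_p}(\varphi_H^t)\ \geq\
\frac{\min(t,\tau(H))}{8n+2}\,\osc H\qquad\text{for all }t>0
\end{equation}
(Theorem \ref{t:flows}). No non-degeneracy is assumed. When $c_1(M)$ is a
torsion class, for example on tori, the rational spectral norm of the flow is
also bounded away from zero (Theorem \ref{t:rational}).

The bound \eqref{f:main} comes from an inequality valid for every Hamiltonian
diffeomorphism and every prime $p$:
\begin{equation}\label{f:prime}
\gamma_{\ff_p}(\varphi)\ \leq\ (4n+1)\,\gamma_{\ff_p}(\varphi^p)
\end{equation}
(Theorem \ref{t:prime}). The essential point is that the constant depends
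neither on $p$ nor on $\varphi$. In particular \eqref{f:conj} holds for every
$\varphi$ if $k$ ranges over the primes (Corollary \ref{c:primes}). We do not
prove \eqref{f:conj} for non-autonomous $\varphi$ and arbitrary $k$. Nor do we
prove the analogue of \eqref{f:aut} for the spectral norm over one fixed
finite field.

Our argument has a parallel in work of K.~Ono and A.~Pajitnov \cite{OP}. They regard
the Floer complex of a regular covering as a complex over the group ring of
the deck group. The cohomology of that group then forces periodic orbits to
exist in degrees where ordinary homology requires none. We work with the
group $\zz/p\zz$, which acts on loops by rotation and has cohomology in every
degree, and we keep track of the action. The resulting estimate says the
following. If $\gamma(\varphi^p)$ is much smaller than $p\gamma(\varphi)$, the
difference must be made up by Floer differentials of $\varphi^p$ in a range of
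degrees. Each degree contributes at most the boundary depth of $\varphi^p$,
and only $O(np)$ degrees can take part.

The analytic input is the equivariant pair-of-pants product of P.~Seidel
\cite{Se} and Shelukhin--Zhao \cite{SZ}, together with the bound of A.~Kislev
and Shelukhin \cite{KS} on the boundary depth. Power operations were applied
to the class of a point in \cite{CGG1,Sh1}, and were combined with barcodes in
\cite{SZ,Sh2}; these are the works closest to ours in method. The
degree-by-degree argument of Section \ref{s:algebra} is akin to the one by
which Ginzburg and J.~Shon \cite{GS} bound equivariant spectral invariants.

\section{Floer complex of a prime iterate}
\label{s:floer}

\subsection{Filtered complexes: definitions}

By a \emph{filtered complex} over a field $\ff$ we mean a finite-dimensional
$\zz$-graded cochain complex $(C,d)$ with a homogeneous basis, each element of
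which is assigned a real level. The level $\ell(z)$ of a chain $z$ is the
largest level of a basis element occurring in it, and we require
$\ell(dz)\leq\ell(z)$. Levels add in tensor products.

The \emph{boundary depth} $\beta(C)$ is the least $\beta\geq0$ such that every
exact $z$ has a primitive $w$ with $\ell(w)\leq\ell(z)+\beta$. If $z$ is
homogeneous, $w$ can be taken homogeneous.

\begin{defi}\label{d:ext}
An \emph{extension} of a filtered complex $C$ is a cochain complex
$$
E=\bigoplus_{k\geq0}C\otimes e_k,\qquad \deg e_k=k,
$$
whose differential has the form
$$
d_E(x\otimes e_k)=\pm\, dx\otimes e_k+\sum_{j>k}d_{jk}(x)\otimes e_j,
\qquad \ell(d_{jk}(x))\leq\ell(x).
$$
We put $\ell(\sum_k x_k\otimes e_k)=\max_k\ell(x_k)$.
\end{defi}

Each $E^m$ is finite-dimensional, and $d_E$ does not increase the level.

Here is the basic example. Let $p$ be a prime, and $G=\zz/p\zz$ with generator
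$\sigma$. Let $W_*$ be the free resolution of $\ff_p$ over $\ff_p[G]$ with one
generator in each degree, whose boundary maps are alternately $1-\sigma$ and
$1+\sigma+\dots+\sigma^{p-1}$. If $G$ acts on a filtered complex $C$ over
$\ff_p$ preserving levels, then
$$
C^*(G;C)=\Hom_{\ff_p[G]}(W_*,C)
$$
is an extension of $C$. It has the periodicity operator
$u(x\otimes e_k)=x\otimes e_{k+2}$, which is a chain map.

\subsection{Review of spectral invariants}

The action of a contractible loop $x$ with a bounding disk $w$ is
$$
\mathcal A_H(x)=\int_{D^2}w^*\omega+\int_0^1H_t(x(t))\,dt .
$$
Suppose that $\varphi_H$ is non-degenerate. The Floer complex $CF(H;\ff)$ is a
filtered complex. Its basis consists of the contractible $1$-periodic orbits,
and the level is the action. We grade it by $n-\mu_{CZ}$, so that its
cohomology is $H^*(M;\ff)$. For a $C^2$-small Morse function the maxima have
degree $0$ and the minima have degree $2n$. Denote by $\beta(H)$ the boundary
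depth of this complex, and by $\nu(H)$ the number of degrees in which the
complex is non-zero.

For a non-zero $\alpha\in H^*(M;\ff)$, let $c(\alpha,H)$ be the least level of
a cocycle representing $\alpha$. Let $\mu$ be a generator of $H^{2n}(M;\ff)$,
and put
$$
c_+(H)=c(1,H),\qquad c_-(H)=c(\mu,H),\qquad
\gamma_\ff(\varphi_H)=c_+(H)-c_-(H).
$$
The following properties hold over every field, see \cite{Sch,Us,KS}.

\begin{enumerate}
\item[(S1)] The functions $c(\alpha,\cdot)$ and $\beta$ are Lipschitz for the
$C^0$-norm of the Hamiltonian, with constants independent of the field. Hence
they extend to all smooth $H$.
\item[(S2)] The number $c(\alpha,H)$ is the action of a contractible
$1$-periodic orbit of $H$. If $H$ is autonomous and $C^2$-small, then
$c_+(H)=\max H$ and $c_-(H)=\min H$.
\item[(S3)] We have $c(\alpha\cup\alpha',H)\leq c(\alpha,H)$ whenever
$\alpha\cup\alpha'\neq0$. By Poincar\'e duality, $c_-(H)\leq c(\alpha,H)$ for
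every non-zero homogeneous $\alpha$.
\item[(S4)] Put $\bar H(t,x)=-H(-t,x)$. The Floer complex of $\bar H$ is dual
to that of $H$. In particular $c_-(\bar H)=-c_+(H)$ and
$\beta(\bar H)=\beta(H)$, and in the non-degenerate case
$\nu(\bar H)=\nu(H)$.
\item[(S5)] The number $\gamma_\ff(\varphi)$ depends only on $\varphi$. It is
positive for $\varphi\neq\mathrm{id}$, and
$\gamma_\ff(\varphi)\leq\|\varphi\|$.
\item[(S6)] (Kislev--Shelukhin) $\beta(H)\leq\gamma_\ff(\varphi_H)$.
\end{enumerate}

From now on we write $\gamma_p$ for $\gamma_{\ff_p}$.

\begin{lemm}\label{l:largep}
For every Hamiltonian diffeomorphism $\varphi$ we have
$\gamma_p(\varphi)\to\gamma_\qq(\varphi)$ as $p\to\infty$.
\end{lemm}

\begin{proof}
By (S1) we may assume that $\varphi=\varphi_H$ is non-degenerate. The Floer
complex $C$ is then defined over $\zz$ and has finite rank. The numbers
$c_+(H)$ and $c_-(H)$ are the least levels $a$ for which the map
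$H^j(C^{\leq a})\to H^j(C)$ is non-zero, with $j=0$ and $j=2n$ respectively.
The ranks of these maps are determined by the ranks of finitely many integer
matrices. For large $p$ these ranks are the same over $\ff_p$ and over $\qq$.
\end{proof}

\subsection{Floer complex and the cyclic group}

The Hamiltonian
$$
H^{(p)}(t,x)=pH(pt,x)
$$
generates $\varphi_H^p$. Its action functional is invariant under the action
of $G=\zz/p\zz$ on the loop space $\mathcal LM$ by rotation. So the functional
descends along the regular covering
$$
\mathcal LM\times S^\infty\longrightarrow(\mathcal LM\times S^\infty)/G .
$$
The equivariant Floer complex is the Floer complex of the base of this
covering. It plays the role of $C^*(G;CF(H^{(p)}))$. The group $G$ also acts
on $CF(H)^{\otimes p}$, by cyclic permutation with Koszul signs. The two
complexes are related by the equivariant pair-of-pants product.

\begin{theo}[Seidel \cite{Se}, Shelukhin--Zhao \cite{SZ}]\label{t:pants}
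Assume that $\varphi_H$ and $\varphi_H^p$ are non-degenerate, and let
$\varepsilon>0$. For suitable auxiliary data, the equivariant Floer complex
$E$ is an extension of $CF(H^{(p)};\ff_p)$ on which $u$ acts as a chain map.
There is a $u$-linear chain map of degree zero
$$
\mathcal P:\ C^*\big(G;CF(H;\ff_p)^{\otimes p}\big)\longrightarrow E
$$
with the following properties:
\begin{enumerate}
\item $\ell(\mathcal P(a))\leq\ell(a)+\varepsilon$ for every chain $a$;
\item the map induced by $\mathcal P$ in cohomology becomes injective after
inverting $u$.
\end{enumerate}
\end{theo}

Seidel treats $p=2$ in the exact setting. Shelukhin and Zhao treat all primes
and include closed symplectically aspherical manifolds. They prove that
$\mathcal P$ induces an isomorphism on Tate cohomology; we need only (2).

\section{Chain complexes over the group ring of $\zz/p\zz$}
\label{s:algebra}

This section uses no symplectic geometry. The first lemma produces a non-zero
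class of high degree in an extension. The proposition after it converts any
such class into a class of the original complex, with control of the level.

\subsection{Tensor powers}

The following fact is standard.

\begin{lemm}\label{l:power}
Let $C$ be a filtered complex over $\ff_p$. Let $x\in C$ be a cocycle of even
degree $m$ which is not exact. Then $x^{\otimes p}\otimes e_0$ is a cocycle of
degree $mp$ in $C^*(G;C^{\otimes p})$, and no power of $u$ annihilates its
class.
\end{lemm}

\begin{proof}
Since $m$ is even, the cocycle $x^{\otimes p}$ is $G$-invariant. This gives
the first claim. Choose a chain map $\lambda$ from $C$ to the field $\ff_p$,
placed in degree $m$, such that $\lambda(x)=1$. Then $\lambda^{\otimes p}$ is
a $G$-equivariant chain map to the trivial module. It sends the class of
$u^k(x^{\otimes p}\otimes e_0)$ to the generator of
$H^{2k}(G;\ff_p)=\ff_p$.
\end{proof}

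\subsection{Descent from an extension}

For a filtered complex $C$ and an integer $m\geq0$, put
$$
\nu_m(C)=\#\{\,j\mid 1\leq j\leq m,\ C^j\neq0\,\}.
$$

\begin{prop}\label{p:descent}
Let $C$ be a filtered complex with $H^j(C)=0$ for $j<0$, and let $E$ be an
extension of $C$. Let $y\in E^m$ be a cocycle which is not exact. Then $C$
contains a homogeneous cocycle $z$ which is not exact and satisfies
$$
\ell(z)\leq\ell(y)+\nu_m(C)\,\beta(C).
$$
\end{prop}

\begin{proof}
Write $y=\sum_ky_k\otimes e_k$ with $y_k\in C^{m-k}$. Call the least $k$ with
$y_k\neq0$ the \emph{order} of $y$, and call this $y_k$ the \emph{leading
term}. The $e_k$-component of the equation $d_Ey=0$ shows that the leading
term is a cocycle of $C$.

Suppose that the leading term is exact. Choose $w\in C^{m-k-1}$ with $dw=y_k$
and $\ell(w)\leq\ell(y)+\beta(C)$. For the appropriate sign, the cocycle
$$
y'=y\mp d_E(w\otimes e_k)
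$$
has no components along $e_0,\dots,e_k$. It is cohomologous to $y$, hence
non-zero, and its order is greater than $k$. Since $d_E$ does not increase the
level,
$$
\ell(y')\leq\ell(y)+\beta(C).
$$

Repeat this step as long as the leading term is exact. The order increases
each time, and it is bounded because $C$ is finite-dimensional. So we arrive
at a cocycle, of some order $k_0$, whose leading term $z\in C^{m-k_0}$ is not
exact. By the hypothesis on $C$ we have $m-k_0\geq0$.

The steps were made at distinct orders $k<k_0$. For each of them
$1\leq m-k\leq m$ and $C^{m-k}\neq0$. So there were at most $\nu_m(C)$ steps,
and each raised the level by at most $\beta(C)$.
\end{proof}

\section{Estimates for the spectral norm}
\label{s:estimates}

\subsection{Prime iterates}

In this subsection the coefficient field is $\ff_p$.

\begin{prop}\label{p:point}
Assume that $\varphi_H$ and $\varphi_H^p$ are non-degenerate, and put
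$N=\min\big(2np,\nu(H^{(p)})\big)$. Then
$$
c_-(H^{(p)})\leq p\,c_-(H)+N\beta(H^{(p)}).
$$
\end{prop}

\begin{proof}
Let $x\in CF^{2n}(H)$ be a cocycle representing $\mu$ with $\ell(x)=c_-(H)$.
Fix $\varepsilon>0$, take $E$ and $\mathcal P$ from Theorem \ref{t:pants}, and
put
$$
y=\mathcal P(x^{\otimes p}\otimes e_0)\in E^{2np}.
$$
By Lemma \ref{l:power} and part (2) of the theorem, $y$ is a cocycle which is
not exact. By part (1), $\ell(y)\leq p\,c_-(H)+\varepsilon$.

The complex $C=CF(H^{(p)})$ has cohomology $H^*(M;\ff_p)$, which vanishes in
negative degrees, and $\nu_{2np}(C)\leq N$. Proposition \ref{p:descent} gives
a cocycle $z\in C$ which represents a non-zero homogeneous class $\alpha$ and
satisfies
$$
\ell(z)\leq p\,c_-(H)+\varepsilon+N\beta(H^{(p)}).
$$
By (S3) we have $c_-(H^{(p)})\leq c(\alpha,H^{(p)})\leq\ell(z)$. Now let
$\varepsilon\to0$.
\end{proof}

\begin{theo}\label{t:prime}
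Let $\varphi=\varphi_H$, and let $p$ be a prime.
\begin{enumerate}
\item We have
$$
p\,\gamma_p(\varphi)\leq\gamma_p(\varphi^p)+4np\,\beta(H^{(p)}),
\qquad
\gamma_p(\varphi)\leq\Big(4n+\frac1p\Big)\gamma_p(\varphi^p).
$$
\item If $\varphi$ and $\varphi^p$ are non-degenerate, then
$$
p\,\gamma_p(\varphi)\leq\big(1+2\nu(H^{(p)})\big)\,\gamma_p(\varphi^p).
$$
\end{enumerate}
\end{theo}

\begin{proof}
Assume first that $\varphi$ and $\varphi^p$ are non-degenerate. Apply
Proposition \ref{p:point} to $\bar H$. Since
$(\bar H)^{(p)}=\overline{H^{(p)}}$, property (S4) gives
$$
-c_+(H^{(p)})\leq-p\,c_+(H)+N\beta(H^{(p)}).
$$
Adding the inequality of Proposition \ref{p:point} for $H$, we obtain
$$
p\,\gamma_p(\varphi)\leq\gamma_p(\varphi^p)+2N\beta(H^{(p)}).
$$
By (S6) we have $\beta(H^{(p)})\leq\gamma_p(\varphi^p)$. The bound
$N\leq2np$ now gives (1), and the bound $N\leq\nu(H^{(p)})$ gives (2).

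For fixed $p$, the Hamiltonians with $\varphi_H$ and $\varphi_H^p$
non-degenerate are $C^\infty$-dense. So (1) holds for every $H$ by (S1).
\end{proof}

Part (2) can also be read as a lower bound, in the manner of \cite{OP}, for
the number of degrees in which $\varphi^p$ has periodic orbits.

\begin{coro}\label{c:primes}
Let $\varphi\neq\mathrm{id}$ be a Hamiltonian diffeomorphism of $M$. There is
$\delta>0$ such that
$$
\|\varphi^p\|\geq\gamma_p(\varphi^p)\geq\delta\qquad
\text{for every prime }p.
$$
\end{coro}

\begin{proof}
By (S5), all the numbers $\gamma_p(\varphi)$ and $\gamma_\qq(\varphi)$ are
positive. By Lemma \ref{l:largep}, $\inf_p\gamma_p(\varphi)>0$. Apply Theorem
\ref{t:prime}(1).
\end{proof}

\subsection{The autonomous case}

Let $H:M\to\rr$ be smooth. The number $\tau(H)$ defined in the Introduction is
positive, since the periods of the non-constant orbits of a Lipschitz vector
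field are bounded below \cite{Yo}. The next lemma is well known.

\begin{lemm}\label{l:short}
For every field $\ff$ and every real $s$ with $0<s\leq\tau(H)$ we have
$\gamma_\ff(\varphi_H^s)=s\osc H$.
\end{lemm}

\begin{proof}
For $s<\tau(H)$, the contractible $1$-periodic orbits of $sH$ are the critical
points of $H$. By (S1) and (S2), the functions $s\mapsto c_\pm(sH)/s$ are
continuous on $(0,\tau(H))$ and take values among the critical values of $H$.
By Sard's theorem they are constant. For small $s$ they equal $\max H$ and
$\min H$, by (S2). The case $s=\tau(H)<\infty$ follows by continuity.
\end{proof}

\begin{theo}\label{t:flows}
Let $M^{2n}$ be a closed symplectically aspherical manifold, and let
$H:M\to\rr$ be a smooth function.
\begin{enumerate}
\item For every $t>0$,
$$
\|\varphi_H^t\|\geq\sup_p\gamma_p(\varphi_H^t)\geq
\frac{\min(t,\tau(H))}{8n+2}\,\osc H .
$$
In particular \eqref{f:aut} holds, and \eqref{f:conj} holds for every
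autonomous Hamiltonian diffeomorphism.
\item We have
$$
\liminf_{t\to\infty}\|\varphi_H^t\|\geq
\frac1{4n}\,\sup_{s>0}\gamma_\qq(\varphi_H^s).
$$
\end{enumerate}
\end{theo}

\begin{proof}
(1) Write $\tau=\tau(H)$. For $t\leq\tau$ use Lemma \ref{l:short}. For
$t>\tau$, Bertrand's postulate gives a prime $p$ with
$t/\tau\leq p\leq2t/\tau$. Put $s=t/p$, so that $\tau/2\leq s\leq\tau$ and
$\varphi_H^t=(\varphi_H^s)^p$. By Theorem \ref{t:prime}(1) and Lemma
\ref{l:short},
$$
(4n+1)\,\gamma_p(\varphi_H^t)\geq\gamma_p(\varphi_H^s)=s\osc H
\geq\frac\tau2\osc H .
$$

(2) Fix $s>0$. By the prime number theorem we can choose primes $p=p(t)$ with
$t/p\to s$ as $t\to\infty$. By (S1) and Lemma \ref{l:largep},
$\gamma_p(\varphi_H^{t/p})\to\gamma_\qq(\varphi_H^s)$. It remains to use the
inequality
$$
\gamma_p(\varphi_H^{t/p})\leq\Big(4n+\frac1p\Big)\|\varphi_H^t\| . \qedhere
$$
\end{proof}

\begin{coro}
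The lower bound for $\|\varphi_H^t\|$ in Theorem \ref{t:flows}(1) also holds
for compactly supported functions $H$ on the standard $\rr^{2n}$, where the
Hofer norm is defined using compactly supported Hamiltonians.
\end{coro}

\begin{proof}
Let $K$ be a compactly supported Hamiltonian with $\varphi_K=\varphi_H^t$.
Choose a cube whose interior contains the supports of $H$ and of all $K_r$,
and glue it into a torus. The numbers $\osc H$, $\tau(H)$ and
$\int_0^1\osc K_r\,dr$ do not change. Apply the theorem on this torus.
\end{proof}

\begin{rema}
For the spectral norm, Theorem \ref{t:flows}(1) is sharp up to the factor
$8n+2$ and a universal constant. Take a small Darboux ball of capacity $a$. It
supports radial functions $H$ with $\tau(H)\osc H$ arbitrarily close to $a$.
For these, $\gamma_\ff(\varphi_H^t)$ never exceeds twice the displacement
energy of the ball, hence never exceeds $2a$.
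\end{rema}

\subsection{Rational coefficients}

In Theorem \ref{t:flows} the prime depends on $t$. When the indices of the
periodic orbits grow at most linearly with the period, Theorem
\ref{t:prime}(2) allows us to let $p$ tend to infinity instead.

\begin{theo}\label{t:rational}
Assume in addition that $c_1(M)$ is a torsion class in $H^2(M;\zz)$. Then for
every non-constant smooth $H:M\to\rr$ we have
$$
\inf_{t\geq1}\gamma_\qq(\varphi_H^t)>0 .
$$
\end{theo}

\begin{proof}
Fix a compatible almost complex structure, and trivialize a tensor power of
the line bundle $\det_{\mathbb C}TM$. Let $x$ be a contractible $1$-periodic
orbit of a Hamiltonian $K$. Up to an error depending only on $n$, the index
$\mu_{CZ}(x)$ is a fixed multiple of the total change of argument, in this
trivialization, of the determinant of the complex linear part of
$d\varphi_K^r$ along $x$. This argument changes at a rate bounded by a
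constant times $\|K_r\|_{C^2(M)}$. Therefore there is $\kappa=\kappa(H)$ such
that
\begin{equation}\label{f:index}
\nu(K)\leq\kappa t
\end{equation}
whenever $t\geq1$, $K$ is non-degenerate, and
$\max_r\|K_r-tH\|_{C^2(M)}\leq1$.

Fix $t\geq1$ and a prime $p\geq t/\tau(H)$. Choose Hamiltonians $F_i$
converging to $(t/p)H$ in $C^\infty$, with $\varphi_{F_i}$ and
$\varphi_{F_i}^p$ non-degenerate. Then $F_i^{(p)}\to tH$, so \eqref{f:index}
applies to $F_i^{(p)}$ for large $i$. Apply Theorem \ref{t:prime}(2) to $F_i$
and let $i\to\infty$. Using Lemma \ref{l:short}, we get
$$
t\osc H=p\,\gamma_p(\varphi_H^{t/p})\leq(1+2\kappa t)\,\gamma_p(\varphi_H^t).
$$
Now let $p\to\infty$ with $t$ fixed. By Lemma \ref{l:largep},
$$
\gamma_\qq(\varphi_H^t)\geq\frac{t\osc H}{1+2\kappa t}
\geq\frac{\osc H}{1+2\kappa}. \qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} H.~Alizadeh, E.~Shelukhin,
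\emph{Invariant sets and spectral rigidity of Hamiltonian diffeomorphisms},
arXiv:2610.12279.

\bibitem{CGG1} E.~\c{C}ineli, V.~Ginzburg, B.~G\"urel,
\emph{From pseudo-rotations to holomorphic curves via quantum Steenrod
squares}, Int. Math. Res. Not. (2022).

\bibitem{CGG2} E.~\c{C}ineli, V.~Ginzburg, B.~G\"urel,
\emph{On the generic behavior of the spectral norm},
Pacific J. Math. 328 (2024).

\bibitem{GG} V.~Ginzburg, B.~G\"urel,
\emph{Approximate identities and Lagrangian Poincar\'e recurrence},
Arnold Math. J. 5 (2019).

\bibitem{GS} V.~Ginzburg, J.~Shon,
\emph{On the filtered symplectic homology of prequantization bundles},
Internat. J. Math. 29 (2018).

\bibitem{KS} A.~Kislev, E.~Shelukhin,
\emph{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021).

\bibitem{OP} K.~Ono, A.~Pajitnov,
\emph{On the fixed points of a Hamiltonian diffeomorphism in presence of
fundamental group}, arXiv preprint, May 2014.

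\bibitem{Po} L.~Polterovich,
\emph{Growth of maps, distortion in groups and symplectic geometry},
Invent. Math. 150 (2002).

\bibitem{Sch} M.~Schwarz,
\emph{On the action spectrum for closed symplectically aspherical manifolds},
Pacific J. Math. 193 (2000).

\bibitem{Se} P.~Seidel,
\emph{The equivariant pair-of-pants product in fixed point Floer cohomology},
Geom. Funct. Anal. 25 (2015).

\bibitem{Sh1} E.~Shelukhin,
\emph{Pseudo-rotations and Steenrod squares}, J. Mod. Dyn. 16 (2020).

\bibitem{Sh2} E.~Shelukhin,
\emph{A symplectic Hilbert--Smith conjecture}, arXiv preprint, 2024.

\bibitem{SZ} E.~Shelukhin, J.~Zhao,
\emph{The $\zz/(p)$-equivariant product-isomorphism in fixed point Floer
cohomology}, J. Symplectic Geom. 19 (2021).

\bibitem{Us} M.~Usher,
\emph{Hofer's metrics and boundary depth},
Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{Yo} J.~Yorke,
\emph{Periods of periodic solutions and the Lipschitz constant},
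Proc. Amer. Math. Soc. 22 (1969).

\end{thebibliography}

\end{document}
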